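\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\title{Near-Optimal Bounds for $k$-Sets and Higher-Order\\ Voronoi Diagrams in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ points in $\R^d$, a $k$-set is a subset of $k$ points that a hyperplane separates from the others. We prove that for every fixed $d\ge2$ and $\varepsilon>0$ there are $O(n^{\lfloor d/2\rfloor}k^{\lceil d/2\rceil-1+\varepsilon})$ $k$-sets. In particular, there are $O(n^{d-1+\varepsilon})$ halving hyperplanes. The bound is tight up to the factor $k^\varepsilon$, so it determines the exponent of the $k$-set problem in every dimension. It follows that the order-$k$ Voronoi diagram of $n$ points in $\R^d$ has complexity $O(n^{\lceil d/2\rceil}k^{\lfloor d/2\rfloor+\varepsilon})$. We also bound colored $j$-facets and higher-order color Voronoi diagrams. The proof combines an induction on the dimension with an entropy analysis of the hyperplanes that cross a hierarchical cutting of a level.
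\end{abstract}

\section{Introduction}

Let $S$ be a set of $n$ points in general position in $\R^d$, where $d\ge2$ is fixed. A \emph{$k$-set} is a $k$-element subset of $S$ cut off by a hyperplane. A \emph{$k$-facet} is an oriented hyperplane through $d$ points of $S$ with exactly $k$ points on its positive side. Under duality these are the cells and the vertices of level $k$ in an arrangement of hyperplanes. The order-$k$ Voronoi diagram of $S$ is the projection of such a level in $\R^{d+1}$.

Random sampling gives a tight bound on the first $k$ levels taken together, namely $\Theta(n^{\lfloor d/2\rfloor}k^{\lceil d/2\rceil})$~\cite{CS}. For planar Voronoi diagrams it also determines each order separately, and Bae, Oliver, and Papadopoulou~\cite{BOP,BOP2} carried this over to colored sites. In higher dimensions their framework again yields only cumulative bounds. The obstacle, already present without colors, is the $k$-set problem: can one level be much larger than the worst-case average? We show that it cannot, up to a factor $k^\varepsilon$. For every $\varepsilon>0$ and $k\ge1$ we prove the following.
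\begin{enumerate}[(1)]
\item The numbers of $k$-sets and of $k$-facets of $S$ are $O(n^{\lfloor d/2\rfloor}k^{\lceil d/2\rceil-1+\varepsilon})$.
\item The Euclidean order-$k$ Voronoi diagram of $S$ has complexity $O(n^{\lceil d/2\rceil}k^{\lfloor d/2\rfloor+\varepsilon})$. In $\R^3$ this is $O(n^2k^{1+\varepsilon})$.
\item For any coloring of $S$ and any $j$, there are $O(n^{d-1+\varepsilon})$ colored $j$-facets. The minimal and maximal order-$k$ color Voronoi diagrams have $O(n^{d+\varepsilon})$ vertices.
\end{enumerate}
For $k\le n/2$, points on the moment curve attain (1) with $\varepsilon=0$. T\'oth~\cite{Toth} constructed sets with $n^{d-1}e^{\Omega(\sqrt{\log n})}$ halving hyperplanes, so $\varepsilon$ cannot be omitted.

The problem goes back to Lov\'asz~\cite{Lov} and to Erd\H{o}s, Lov\'asz, Simmons, and Straus~\cite{ELSS}, who conjectured the bound $O(n^{1+\varepsilon})$ in the plane. Dey's planar bound $O(nk^{1/3})$~\cite{Dey} was recently improved to $O(nk^{1/3-c})$ for an unspecified $c>0$~\cite{OAI}. The known bounds are $O(nk^{3/2})$ in $\R^3$~\cite{SST} and $O(n^2k^{2-1/18})$ in $\R^4$~\cite{Sha}. For $d\ge5$, point selection theorems give $O(n^{d-c_d})$~\cite{ABFK}, and Rubin~\cite{Rub} obtained $c_d$ of order $d^{-5}$. For colored $j$-facets, Katoh and Tokuyama~\cite{KT} proved $O(j^{1/3}n)$ in $\R^2$ and $O(j^{2/3}n^2)$ in $\R^3$.

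Our proof covers a level by a hierarchy of cuttings. If the number of simplices grows with an exponent above $d-1$, then an average hyperplane meets a number of them that grows with an exponent above $d-2$. We choose a family of test hyperplanes that is extremal for this behavior and prove two incompatible statements about it.

First, no large subfamily is non-crossing. By induction on $d$, a hyperplane that meets so many simplices must cut off local maxima of nearby levels, and a non-crossing family can cut off only few of them. Second, some large subfamily is non-crossing. Crossings force the local distribution of heights to be nearly periodic, hence nearly uniform, and this contradicts extremality.

Several ingredients have earlier sources. Hierarchical cuttings are due to Chazelle~\cite{Cha}, and a coarse-scale estimate for a level is also central in~\cite{OAI}. Lemma~\ref{lem:peaks} is a form of the lemmas of Lov\'asz~\cite{Lov}, Clarkson~\cite{Cla}, and G\"artner and Welzl~\cite{GW}. Passing to a distribution of extremal entropy and examining it scale by scale follows Furstenberg~\cite{Fur} and Hochman and Shmerkin~\cite{HoS}. Deducing uniformity from a lack of entropy growth, or from a shear, is a theme of~\cite{Hoc,EK,Orp,Wu}. We use no theorem from these works in ergodic theory and fractal geometry.

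Section~\ref{sec:levels} states the covering theorem behind our results and collects the geometric tools. Section~\ref{sec:probes} constructs the extremal family and proves the first statement. Section~\ref{sec:chain} proves the second. Results (1)--(3) are derived in Section~\ref{sec:appl}.

\section{Levels, cuttings, and exposed points}\label{sec:levels}

We write points of $\R^d$ as $(x,y)$ with $x\in\R^{d-1}$, and identify a non-vertical hyperplane with the affine function of $x$ whose graph it is. For a finite set $\Gamma$ of oriented hyperplanes, let $\Gamma(z)$ consist of those that have $z$ strictly on their positive side. The \emph{level} of $z$ is $\ell(z)=|\Gamma(z)|$, and
\[ \dist(z,z')=|\Gamma(z)\mathbin{\triangle}\Gamma(z')|. \]
We call $\Gamma$ \emph{simple} if the hyperplanes through any one point have independent normals. We call it \emph{upward} if its members are non-vertical and their positive sides are above them. A \emph{cell} is an open $d$-simplex. Coverings and subdivisions by cells are understood up to a null set. Logarithms are binary.

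\begin{theorem}\label{thm:cover}
Let $\Gamma$ be simple and upward in $\R^d$, and let $\Delta$ be a cell met by at most $N$ of its hyperplanes. For all $k$, $R\ge1$, and $\varepsilon>0$, the set $\{z\in\Delta:|\ell(z)-k|\le N/R\}$ can be covered by $O_{d,\varepsilon}(R^{d-1+\varepsilon})$ disjoint cells in $\Delta$, each met by at most $N/R$ hyperplanes.
\end{theorem}

The theorem is immediate for $d=1$. Sections~\ref{sec:probes} and~\ref{sec:chain} give the induction step.

\begin{lemma}\label{lem:cut}
Let $\Gamma$ be simple, let at most $N$ of its hyperplanes meet a cell $\Delta$, and let $r$ be large. Then $\Delta$ can be subdivided into at most $r^{d+1}$ cells, its \emph{children}, each met by at most $N/r$ hyperplanes. All but $r^{d-1}\log^{O(1)}r$ children $C$ are \emph{inner}: we have $\dist(v,z)>10N/r$ for all $v\in C$ and $z\notin\Delta$, even if only hyperplanes meeting $\Delta$ are counted.
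\end{lemma}
\begin{proof}
Discard the hyperplanes missing $\Delta$. Sample the others with probability $\min\{1,cr\log r/N\}$, for a large constant $c$. By the standard sampling bounds for bounded VC-dimension~\cite{HPS}, we may assume three things. The sample has size $s=O(r\log r)$. It meets every cell that more than $N/r$ hyperplanes meet. It has $O(\log r)$ members in each set $\Gamma(v)\mathbin{\triangle}\Gamma(z)$ of size at most $10N/r$.

Take the barycentric subdivision of its arrangement inside $\Delta$. A child that is not inner lies in a face from which a segment reaches $\partial\Delta$ after $O(\log r)$ crossings. The faces that need no crossing have total complexity $O(s^{d-1})$ by the zone theorem~\cite{ESS}. The Clarkson--Shor technique~\cite{CS} then gives $s^{d-1}\log^{O(1)}r$ for all these faces.
\end{proof}

A \emph{chain} over a convex set $\Omega\subseteq\R^{d-1}$ is a family of non-vertical hyperplanes with $p_1<\dots<p_s$ on $\Omega$. Let $\Omega$ be a polytope. Define $\tau$ on $\Omega\times\R$ to be $i$ on $p_i$, affine in $y$ between consecutive members, and of slope $1$ in $y$ elsewhere. Its level sets are pieces of hyperplanes. Hence the lexicographic order by $(\tau,x)$ is strictly monotone along every segment.

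Let $\Gamma$ be upward, and simple even together with the walls of $\Omega\times\R$. For a nonempty $G\subseteq\Gamma$, consider the largest point of $\Omega\times\R$ lying on or below all members of $G$. Such points are the \emph{peaks} of $\Gamma$. A peak is \emph{proper} if it lies on no wall.

\begin{lemma}\label{lem:peaks}
There are at most $\binom{j+d-1}{d-1}$ proper peaks of level $j$. Equality holds if $j<|\Gamma|$ and all peaks of level at most $j$ are proper.
\end{lemma}
\begin{proof}
A peak $w$ is a vertex lying on $b(w)\le d$ members of $\Gamma$, and it is proper exactly when $b(w)=d$. By monotonicity, $G$ yields $w$ exactly when it contains these $b(w)$ members and misses $\Gamma(w)$. Put each hyperplane into $G$ with probability $1-z$, sum over the outcomes, and divide by $(1-z)^d$:
\[ \sum_w \frac{z^{\ell(w)}}{(1-z)^{d-b(w)}}=\frac{1-z^{|\Gamma|}}{(1-z)^d}. \]
Every term on the left has nonnegative coefficients. Compare the coefficients of $z^j$.
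\end{proof}

A section of an upward arrangement need not be upward. The next lemma extends the covering bound to those points of a section that can reach its boundary with few ascending crossings. Here $\Gamma$ may be any list of affine functions.

\begin{lemma}\label{lem:exposed}
Assume Theorem~\ref{thm:cover} in dimensions at most $m$. Let $\Gamma$ consist of at most $N$ oriented hyperplanes in $\R^m$, and let $t=N/R$ with $R\ge1$. Let $X$ be finite, and let $z\colon X\to\R^m$ satisfy $\conv X\cap\conv z(X)=\emptyset$ and
\[ |\ell(v)-k|\le t,\qquad |\Gamma(z(v))\setminus\Gamma(v)|\le t\qquad(v\in X). \]
Then $X$ splits into $O(R^{m-1+\varepsilon})$ sets of $\dist$-diameter at most $3t$.
\end{lemma}
\begin{proof}
We use induction on $m$. For $m=0$ the hypothesis forces $X=\emptyset$. Perturb $\Gamma$ so that it is simple and avoids $X\cup z(X)$, keeping the sets $\Gamma(\cdot)$ at these points. Enclose $X$ in a cell whose closure misses $\conv z(X)$, and subdivide recursively as follows. Cells missing $X$ are discarded, and a point of $X$ that falls into an uncovered null set is moved slightly.

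For a cell $C$, call a hyperplane \emph{passive} if it belongs to $\Gamma(z(v))$ for all $v\in X\cap C$. Each such $v$ is on the positive side of all but $t$ passive hyperplanes. Call a hyperplane \emph{active} if it is not passive and separates two points of $X\cap C$. Every cell has a \emph{size} of the form $N/r^j$ that bounds its number of active hyperplanes. The diameter of $X\cap C$ is at most the size plus $2t$.

Let $r$ be a large constant and $\Lambda=r^i$ a much larger one. A cell of size at most $8r\Lambda t$ is finished by $O(1)$ rounds of Lemma~\ref{lem:cut}, which bring the size down to $t$. To any other cell we apply Lemma~\ref{lem:cut} with its active hyperplanes, obtaining children of some size $N'>8\Lambda t$. In each inner child $C$ fix $v_0\in X\cap C$. Call an active hyperplane \emph{exceptional} if it belongs to $\Gamma(z(v_0))$.

Suppose that $C$ has at most $N'/(4\Lambda)$ exceptional hyperplanes. A projective map that keeps $C$ bounded and sends $z(v_0)$ to downward infinity makes the other active hyperplanes upward. On $X\cap C$ their level is within $2t+N'/(4\Lambda)\le N'/(2\Lambda)$ of a constant. By Theorem~\ref{thm:cover}, we can replace $C$ by $O(\Lambda^{m-1+\varepsilon/2})$ cells of size $N'/\Lambda$.

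The remaining inner children are \emph{heavy}. We count those of size $N'=N/r^j$. Let $h$ be exceptional for an inner child $C$. Then $h$ contains a point $v'$ between two points of $X\cap C$, and a point $z'$ between two points of $z(X\cap C)$. By convexity,
\[ |\ell(v')-k|\le N'+3t,\qquad |\Gamma(z')\setminus\Gamma(v')|\le N'+4t. \]
Apply the induction hypothesis inside $h$, with $2N'$ in place of $t$. The points $v'$ of all these children split into $O(r^{j(m-2+\varepsilon/2)})$ sets of diameter at most $6N'$. Since the children are inner, each set lies in a single parent and accounts for $O(1)$ children. Summing over $h$ and dividing by $N'/(4\Lambda)$ gives $O(r^{j(m-1+\varepsilon/2)})$ heavy cells.

We recurse on the non-inner children, the replacement cells, and the heavy cells. The number $a_j$ of cells of size $N/r^j$ therefore satisfies
\[ a_j\le r^{m-1+\varepsilon/2}a_{j-1}+O_r(\Lambda^{m-1+\varepsilon/2})\,a_{j-1-i}+O(r^{j(m-1+\varepsilon/2)}). \]
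For large $r$, and then large $\Lambda$, this gives $a_j=O(r^{j(m-1+\varepsilon)})$. Only values $r^j=O(R)$ occur.
\end{proof}

\section{Extremal families of test hyperplanes}\label{sec:probes}

Let $d\ge2$ and assume Theorem~\ref{thm:cover} in lower dimensions. Fix $0<\delta<1$, and fix $r=2^b$ so large that Lemma~\ref{lem:cut} gives at most $r^{d-1+\delta/4}$ non-inner children.

Given $\Gamma,\Delta,N,k$ as in the theorem, put $N_j=N2^{-j}$. A \emph{hierarchy} is obtained by applying Lemma~\ref{lem:cut} repeatedly, starting from $\Delta$. Each step increases the \emph{depth} by $b$, so all depths are multiples of $b$, and a cell of depth $j$ is met by at most $N_j$ hyperplanes. We keep such a cell only if it contains a point with $|\ell-k|\le N_j$. All its points then satisfy $|\ell-k|\le2N_j$.

The descendants of any cell again form a hierarchy. Hence the maximum number of cells of depth $j$, over all hierarchies, is submultiplicative and equals $2^{\gamma j+o(j)}$ for some $\gamma$. If $\gamma<d-1+\delta$, we obtain Theorem~\ref{thm:cover} with $\varepsilon=\delta$: take the largest depth with $2^j\le R$ and subdivide once more. \emph{From now on we assume $\gamma\ge d-1+\delta$ and seek a contradiction.}

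\subsection{Probes}

A \emph{probe} of length $J$ is a finitely supported random pair $(p,C)$, where $C$ is a cell of depth $J$ in a fixed hierarchy and $p$ is any hyperplane meeting $C$. Write $C_j$ for the ancestor of $C$ at depth $j$. With $H$ denoting Shannon entropy and $\alpha=\delta/(4d)$, the \emph{score} of the probe is
\[ \Phi=H(C)+\alpha H(C\mid p). \]

If $[0,J]$ is cut into intervals $[j,j']$, the score is the sum of the terms
\[ H(C_{j'}\mid C_j)+\alpha H(C_{j'}\mid C_j,p), \]
each an average of scores of probes of length $j'-j$. So the supremum of the scores is subadditive in the length. It lies between $\varphi J$ and $\varphi J+\sigma(J)$, for a constant $\varphi$ and a nondecreasing function $\sigma(J)=o(J)$. Conditioning on a random variable $Z$ lowers the average score by at most $2H(Z)$.

\begin{lemma}\label{lem:phi}
$\varphi\ge\gamma+\alpha(\gamma-1)$.
\end{lemma}
\begin{proof}
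Take a hierarchy with at least $2^{\gamma J}$ cells of depth $J$, and classify these cells by the last step to an inner child on their path. For some $j$, the number $a$ of cells of depth $j$ that have an inner child satisfies
\[ a\,2^{(d-1+\delta/4)(J-j)}\ge2^{\gamma J-o(J)}. \]
Since $a\le2^{\gamma j+o(J)}$, we get $j=J-o(J)$ and $\log a\ge\gamma J-o(J)$.

Each of these $a$ cells is met by more than $N_j/r$ hyperplanes, as one sees by walking vertically up from its inner child. Choose $C$ uniformly among the $a$ cells, and $p$ uniformly among the members of $\Gamma$ meeting $C$. Then $H(C\mid p)=H(C)-H(p)+H(p\mid C)\ge\log a-j-b$.
\end{proof}

\begin{lemma}\label{lem:chain}
There is $c>0$ with the following property. If the hyperplanes of a probe of length $L$ are all vertical, or form a chain over the projection of the root cell, then $\Phi\le(\varphi-c)L+O(1)$.
\end{lemma}
\begin{proof}
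Discard the members of $\Gamma$ that miss the root, adjusting $k$. Fix $\theta>0$ small in terms of $d$ and $\delta$. Up to rounding, let
\[ L_0=(1-2\theta)L,\qquad L_1=(1-\theta)L,\qquad L_2=(1-\theta^2)L, \]
and put $\Delta_i=C_{L_i}$. For each pair $(p,C)$ fix a point $v\in p\cap C$.

At a cost $O(1)$, we condition on the first of the following three cases that applies. In each case we find an interval of length $\Omega(L)$ whose score per unit length is below $\varphi$ by a constant. This suffices, because the other intervals contribute at most $\varphi$ times their length plus $o(L)$. Note that $(1+\alpha)(d-1+\delta/2)<\gamma\le\varphi$.

\emph{Case 1: the path to $C$ has no inner step in $[L_0,L_1]$, or none in $[L_2,L]$.} Condition on which of the two holds. That interval has entropy at most $d-1+\delta/4$ per unit length.

\emph{Case 2: some $z$ on the relative boundary of $p\cap\Delta_1$ has $|\Gamma(z)\setminus\Gamma(v)|\le2N_L$.} This always holds for vertical $p$, with $z$ below $v$. Fix $p$, $\Delta_1$, and the facet of $p\cap\Delta_1$ containing $z$. Apply Lemma~\ref{lem:exposed} inside $p$ to the hyperplanes meeting $\Delta_1$. The possible points $v$ split into $O(2^{(d-2+\theta)\theta L})$ sets of diameter at most $6N_L$. Because of the inner step in $[L_2,L]$, each set lies in one cell $\Delta_2$. Thus
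\[ H(\Delta_2\mid\Delta_1,p)\le(d-2+\delta/2)(L_2-L_1)+O(1). \]
Also $H(\Delta_2\mid\Delta_1)\le\gamma(L_2-L_1)+o(L)$. By Lemma~\ref{lem:phi}, the interval $[L_1,L_2]$ is as required.

\emph{Case 3: neither holds.} Put $m=\lfloor N_L\rfloor$ and $U=\Gamma\setminus\Gamma(v)$, so that $|U|>m$. For $Z\subseteq U$ with $|Z|\le m$, let $V_Z$ be the region on or below all members of $U\setminus Z$. The convex set $V_Z\cap p$ contains $v$ and avoids the relative boundary of $p\cap\Delta_1$, so it lies in $\Delta_1$.

Call the part of $V_Z$ on or above $p$ a \emph{cap}. If $w$ is in the cap, its vertical projection $w'$ onto $p$ lies in $V_Z\cap p\subseteq\Delta_1$. Since $\ell(w)\le\ell(v)+m$, we have
\[ \dist(w,w')=\ell(w)-\ell(w')\le5N_{L_1}. \]
By the inner step in $[L_0,L_1]$, the cap is a compact subset of $\Delta_0$.

Inside the projection of the root, choose a generic polytope $\Omega$ whose interior contains the projections of all the finitely many caps. A peak of $U$ with a set $Z$ of at most $m$ members of $U$ below it is the largest point of $V_Z$ over $\Omega$. It is at least as large as $v$, so it lies in a cap and is proper. By the equality in Lemma~\ref{lem:peaks}, the cell $\Delta_0$ contains $\binom{m+d}{d}$ proper peaks of $U$.

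These are also peaks of $\Gamma$, with levels within $2N_{L_0}$ of $k$. By the inequality in the same lemma, the number of possible cells $\Delta_0$ is
\[ O\big((N_{L_0}+1)N^{d-1}/(m+1)^d\big)=O(2^{(d-1+2\theta)L}). \]
So $H(\Delta_0)\le(d-1+\delta/2)L_0+O(1)$, and $[0,L_0]$ is as required.
\end{proof}

Call a sequence of probes with $J\to\infty$ \emph{extremal} if $\Phi\ge\varphi J-o(J)$. Identifying hyperplanes that meet the same cells does not decrease the score, and leaves $2^{O(J)}$ hyperplanes. By a diagonal argument there is thus a least $\chi<\infty$ such that some extremal sequence has $H(p)\le\chi J+o(J)$. Consequently,
\begin{equation}\label{eq:minimal}
H(p)\ge\chi J-o(J)\quad\text{for every extremal sequence.}
\end{equation}

\begin{lemma}\label{lem:robust}
There are probes $\PP$ with $J\to\infty$, and a number $e_J=o(J)$, such that the following hold. The set $P$ of hyperplanes used has size at most $2^{\chi J+o(J)}$. Every distribution of density at most $2^t$ with respect to $\PP$ has score at least $\varphi J-2t-e_J$.
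\end{lemma}
\begin{proof}
Take an extremal sequence $\PP_0$ attaining $\chi$, and put
\[ \iota(p,C)=-\log\PP_0(C)-\alpha\log\PP_0(C\mid p). \]
For a distribution of density at most $2^t$, the mean of $\iota$ exceeds the score by at most $2t$. Indeed, the difference is a relative entropy plus $\alpha$ times a conditional relative entropy, and each of these is at most $t$.

Conditioning on the event $\iota>\varphi J+\sigma(J)+2t$ therefore shows that it has probability at most $2^{-t}$. Since $\E\iota\ge\varphi J-o(J)$, we get $\iota\ge\varphi J-o(J)$ with probability $1-o(1)$. For fixed $\varepsilon>0$, Markov's inequality gives $\PP_0(p)\ge2^{-(\chi+\varepsilon)J}$ with probability bounded away from zero. Let $\varepsilon\to0$ slowly, and let $\PP$ be $\PP_0$ conditioned on both events.
\end{proof}

Fix these probes, and a depth $L=o(J)$ with $e_J+\sigma(J)+\log J=o(L)$.

\begin{lemma}\label{lem:avoid}
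Let $j\le J-L$, and assign to each pair $(p,C_j)$ a list of $J^{O(1)}$ vertical hyperplanes. With $\PP$-probability $1-o(1)$, the closure of $C_{j+L}$ meets none of them.
\end{lemma}
\begin{proof}
Replace each hyperplane by two nearby translates, so that we may consider the open cell. If the failure probability is bounded away from zero, condition on failure. The score is still at least $\varphi J-o(L)$. Let $h$ be a listed hyperplane meeting $C_{j+L}$. Then
\[ H(C_{j+L}\mid C_j,p)\le H(C_{j+L}\mid C_j,h)+O(\log J). \]
By Lemma~\ref{lem:chain}, the score is at most $\varphi J-cL+o(L)$, a contradiction.
\end{proof}

\subsection{Frames}

We now select a bounded configuration of cells that serves many hyperplanes at once. Coordinates may have arbitrarily many orders of magnitude, and we use ultrametrics to control them.

Triangulate the closed projection of each cell into $O(1)$ simplices, and \emph{mark} their vertices and centroids. Since cells are open, we may perturb the members of $P$ to be non-vertical and to have distinct values at each marked point.

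Mendel and Naor~\cite{MN} proved that every $n$-point metric space has a subset of size at least $n^{1-\varepsilon}$ that embeds in an ultrametric with distortion $O(1/\varepsilon)$. Apply this repeatedly with $\varepsilon=1/J$, and put $A=J^2$. For each marked point $y$ we obtain a partition of $P$ into $O(J)$ \emph{classes}, each with an ultrametric $\rho_y$ satisfying
\[ |p(y)-q(y)|\le\rho_y(p,q)\le A\,|p(y)-q(y)|. \]

The balls of a class form a tree. Consider a ball containing $p$, and the fraction of its members that lie in its child containing $p$. The diameter of the ball is a \emph{scale of $p$} if this fraction is at most $1-1/J$. It is a \emph{light} scale if the fraction is below $1/J$. At each marked point, $p$ has $O(J^2)$ scales and $O(J/\log J)$ light scales.

\begin{lemma}\label{lem:merge}
Let $X\subseteq P$ lie in one class at $y$ and in one class at $y'$, and let $I$ be an interval. Suppose that no $p\in X$ has scales $\rho$ at $y$ and $\rho'$ at $y'$ with $\rho/\rho'\in I$. Then $X$ splits into $2^{o(J)}$ parts such that $\rho_y(p,q)/\rho_{y'}(p,q)\notin I$ for distinct $p,q$ in one part.
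\end{lemma}
\begin{proof}
List the light scales of $p$ in decreasing order, as $\rho_i$ at $y$ and $\rho'_j$ at $y'$. Group the hyperplanes by the lengths of the two lists and by the set of pairs $(i,j)$ for which $\rho_i/\rho'_j$ is below $I$. This set is a staircase, so there are $2^{O(J/\log J)}$ parts.

Suppose that $p,q$ lie in one part and have distances $\rho,\rho'$ with $\rho/\rho'\in I$. Each distance is a scale of at least one of $p,q$, and neither hyperplane has both as scales. Say $\rho$ is a scale of $p$ only and $\rho'$ is a scale of $q$ only. Then both are light, with positions $i$ and $j$ in the respective lists.

The light scales of $p$ and $q$ at $y$ that exceed $\rho$ coincide, so the $i$th one of $q$ is below $\rho$. Likewise, the $j$th light scale of $p$ at $y'$ is below $\rho'$. Hence the $(i,j)$ ratio is above $I$ for $p$ and below $I$ for $q$, a contradiction.
\end{proof}

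A \emph{frame} is a complete rooted tree of constant height $M$ with $2d^4$ children per internal node. A node of \emph{generation} $t$ carries a cell of depth $2tL$ inside the cell of its parent. If $t\ge1$, the node $u$ also has a \emph{base} $\Sigma_u$. This is the simplex, in the triangulation at depth $(2t-1)L$, whose interior contains the closed projection of the cell of $u$.

Each base lies in the interior of the parent's base. The $d$ barycentric coordinate functions of $\Sigma_u$ are the \emph{charts} of $u$. They are positive on the bases of all proper descendants.

\begin{lemma}\label{lem:frame}
For every fixed $M$ and large $J$, there are a frame and a nonempty $B\subseteq P$, contained in one class at each marked point of its bases, with the following properties.
\begin{enumerate}[(F1)]
\item No hyperplane of $\R^{d-1}$ meets the bases of $d$ siblings.
\item Let $\mu_i$ and $y_i$ be the charts and base vertices of a proper ancestor $u'$ of $u$. Let $\lambda$ be a chart of a proper ancestor of $u'$. The functions $\lambda(y_i)\mu_i/\lambda$, whose sum is $1$, each vary by at most $A^{-M-1}$ on $\Sigma_u$.
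\item Let $y,y'$ be marked points of bases of nodes outside the subtree of $u$. Let $\lambda,\lambda'$ be charts of proper ancestors of $u$, with $\lambda(y),\lambda'(y')>0$. Let $g=p-q$ for distinct $p,q\in B$. On $\Sigma_u$, the ratio of
\[ |g(y)|\,\lambda/\lambda(y)\quad\text{to}\quad|g(y')|\,\lambda'/\lambda'(y') \]
either varies by a factor at most $2$ or never equals $1$.
\item For every node $u$ and nonempty $B'\subseteq B$, there is a probe of length $J$ with $p$ uniform in $B'$, with $C$ inside the cell of $u$, and with score at least $\varphi J-2\log(|B|/|B'|)-o(J)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Draw $p$ from $\PP$. Draw the cell of each node independently, from $\PP$ conditioned on $p$ and on the cell of the parent. By Lemma~\ref{lem:avoid}, with probability $1-o(1)$ each base $\Sigma_u$ exists. With the same probability it misses any prescribed $J^{O(1)}$ hyperplanes that depend only on $p$ and on the nodes outside the subtree of $u$. We prescribe three lists.

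For (F1), take a hyperplane through each set of at most $d-1$ vertices of the siblings' bases. If $d$ bases have a common transversal, the orientation determinant does not have a constant strict sign on their vertex tuples. Changing one vertex at a time, we find that one base meets the affine hull of at most $d-1$ vertices of the others. This is excluded.

For (F2), take the level sets of the given functions at multiples of $A^{-M-1}$.

For (F3), let $f=(\lambda'/\lambda'(y'))/(\lambda/\lambda(y))$, and assume that $f$ is not constant. Take the hyperplanes $f=2^i\rho/\rho'$, where $\rho,\rho'$ are scales of $p$ at $y,y'$ and $|i|\le\log A+1$. Suppose that $f(\Sigma_u)=[a,a']$ with $a'>2a$. Then no ratio $\rho/\rho'$ lies in $I=[a/A,Aa']$. The conclusion of Lemma~\ref{lem:merge} for this $I$ implies (F3).

With probability $1-o(1)$ we also have $\PP(p)\ge1/(J|P|)$, and each drawn cell has probability $2^{-o(J)}$ given $p$. There are only $2^{o(J)}$ possible frames. So one of them has all these properties for a set of hyperplanes of probability $2^{-o(J)}$. Split this set by classes, by $\lfloor\log\PP(p)\rfloor$, and by the $O(1)$ applications of Lemma~\ref{lem:merge}. Let $B$ be the most probable of the $2^{o(J)}$ parts.

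For (F4), draw $p$ uniformly from $B'$, and then $C$ from $\PP$ given $p$ and the cell of $u$. The density is at most $2^{o(J)}|B|/|B'|$, so Lemma~\ref{lem:robust} applies.
\end{proof}

\section{Finding a large chain}\label{sec:chain}

We show that a large part of $B$ is a chain over some base. Constants are chosen in this order: $\beta$ small, $K$ large, $\eta$ and $1/K'$ small, $\xi$ small, and $M$ large. Finally $J\to\infty$. Constants in $O(\cdot)$ do not depend on these choices unless indicated. Throughout, $p$ is uniform in $B$.

For $s\in\{0,\dots,4\}$ and $w\in\mathbb Z$, let $\D^s_w$ be the partition of $\R$ into half-open intervals with endpoints $2^{-w}(\mathbb Z+s_w/5)$, where $s_w\equiv2^ws\pmod5$. For each $s$ these partitions are nested, and for each $w$ all five shifts occur. Given a chart $\lambda$, the \emph{value of $p$ at $x$} is $Y_x(p)=p(x)/\lambda(x)$. Through these values we regard $\D^s_w$ as a partition of $B$.

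Let $\Sigma$ be a base of generation $t$, and $\lambda$ a chart of a proper ancestor. Consider the ultrametric $\max_y\rho_y/\lambda(y)$, where $y$ runs over the vertices of $\Sigma$. It lies between $\max_\Sigma|(p-q)/\lambda|$ and $A$ times this number. Let $\Q_w(\Sigma)$ be the partition of $B$ into its closed balls of radius $A^t2^{-w}$. This partition becomes finer as $w$ grows, and coarser when $\Sigma$ is replaced by the base of a descendant.

Two charts are \emph{comparable} on a base if their ratio varies there by a factor that stays bounded as $J\to\infty$. This is an equivalence relation.

\begin{lemma}\label{lem:samples}
For large $M$ there are generations $t_0<t_1<t_2<t_3$, at least $d+3$ apart, and a node $u_1$ of generation $t_1+1$, as follows. Let $\Sigma$ be the base of its parent, and call the charts of its ancestor in generation $t_0$ the \emph{main charts}. Under each descendant $v$ of $u_1$ that is at most $d+1$ generations below it, one can choose a leaf. Let $x_v$ be the centroid of the base of this leaf, and let $E_v\supset D_v$ be the bases of its ancestors in generations $t_2$ and $t_3$. Then:
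\begin{enumerate}[(i)]
\item every chart of $E_v$ is comparable on $D_v$ to a main chart;
\item summing over all $v$, main charts $\lambda$, $s$, and $w$, with values taken at $x_v$, the conditional mutual informations satisfy
\[ \sum I\big(\D^s_{w+K'};\Q_w(\Sigma)\bigm|\D^s_{w-4K},\Q_w(D_v)\big)=O(\xi J). \]
\end{enumerate}
\end{lemma}
\begin{proof}
Take a uniformly random path with bases $\Sigma_1\supset\dots\supset\Sigma_M$, and take values at the centroid of $\Sigma_M$. For $t<t'$, let $\kappa(t,t')$ be the expected number of comparability classes on $\Sigma_{t'}$ among the charts of $\Sigma_t$. With $\lambda$ running over these charts, let
\[ \Psi(t,t')=\E\sum_{\lambda,s,w}H\big(\D^s_{w+K'}\bigm|\D^s_{w-4K},\Q_w(\Sigma_{t'})\big). \]
Dropping $\Q_w$ and telescoping gives $\Psi\le5d(K'+4K)\log|B|=O_{K,K'}(J)$.

By Ramsey's theorem there are four multiples of $d+3$ such that, over their pairs, both $\kappa$ and $\Psi/J$ vary by at most $\xi$. By (F2), each chart of $\Sigma_{t_0}$ is comparable on $\Sigma_{t_3}$ to a chart of $\Sigma_{t_2}$. So the converse fails with probability at most $\kappa(t_2,t_3)-\kappa(t_0,t_3)\le\xi$. The expected mutual information along the path is $\Psi(t_0,t_3)-\Psi(t_0,t_1)\le\xi J$.

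Choose $u_1$ and the leaves at random. The number of nodes $v$ depends only on $d$, so Markov's inequality finishes the proof.
\end{proof}

We call the points $x_v$ \emph{samples}. By (F2), in every main chart and uniformly in $w$,
\begin{equation}\label{eq:parallel}
p,q\text{ in one ball of }\Q_w(\Sigma)\ \Longrightarrow\ (p-q)/\lambda\text{ varies by }o(2^{-w})\text{ on }\Sigma_{u_1}.
\end{equation}

\subsection{Values are rarely spread evenly}

Fix a main chart $\lambda$, a sample $x$, and $s$. Let $S_w(p)$ be the intersection of the members of $\Q_w(\Sigma)$ and $\D^s_{w-K}$ containing $p$. We call $w$ \emph{flat} for $p$ if each interval of $\D^s_w$ contains at most a $2^{8-K}$ fraction of $S_w(p)$.

\begin{lemma}\label{lem:flat}
The expected number of flat $w$ is at most $\varepsilon_KJ+o(J)$, where $\varepsilon_K\to0$ as $K\to\infty$, independently of $M$.
\end{lemma}
\begin{proof}
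Only finitely many $w$ are flat for $p$. Let $w_1$ be the least one, and let $w_{i+1}$ be the least one that is at least $w_i+K$. This gives $n=n(p)$ indices, and it suffices to bound $K\E n$.

Put $S_i=S_{w_i}(p)$, and let $S_i'$ be its part in the $\D^s_{w_i}$-interval of $p$. Then
\begin{equation}\label{eq:saving}
B=S_0'\supseteq S_1\supseteq S_1'\supseteq S_2\supseteq\cdots,\qquad|S_i'|\le2^{8-K}|S_i|.
\end{equation}
In particular $n=O(J/K)$. All members of $S_i$ have the same $w_1,\dots,w_i$. So for each $i$ the possible sets $S_i$ are disjoint, as are the possible sets $S_i'$.

Take the probe $(p,C)$ given by (F4) for $u_1$ and $B$. Fix a representative $p_i$ of each possible $S_i$, and put
\[ \zeta_i(x',y)=2^{w_i}\big(y-p_i(x')\big)/\lambda(x'). \]
The level sets of $\zeta_i$ are hyperplanes. By~\eqref{eq:parallel}, on the part of $p$ over $\Sigma_{u_1}$ we have $|\zeta_i|\le2^K+1$, and $\zeta_i$ is within $2$ of a number $a_i$ determined by $S_i'$. The \emph{$i$-width} of a cell is the length of its image under $\zeta_i$. Let $\nu\le n$ be maximal such that $C$ has $i$-width below $8$ for all $i\le\nu$.

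\emph{Indices beyond $\nu$.} If $\nu<n$, let $p'$ be one of the hyperplanes $\zeta_{\nu+1}=a_{\nu+1}\pm3$ that meets $C$. Otherwise let $p'=p$. Since $H(p'\mid p)=O(\log J)$, the probes $(p',C)$ are extremal. Apart from $O(\log J)$ bits, $p'$ is determined by $S'_{\nu+1}$, or by $p$ if $\nu=n$. So~\eqref{eq:saving} gives
\[ H(p')\le\log|B|-(K-8)\E(n-\nu-1)+O(\log J). \]
Since $\log|B|\le\chi J+o(J)$, it follows from~\eqref{eq:minimal} that $\E(n-\nu)=o(J)$.

\emph{Indices up to $\nu$.} Let $j_0'$ be the depth of the cell of $u_1$. For $i\le\nu$, let $j_i\ge j_{i-1}'$ be the first depth at which the $i$-width is below $2^{K+3}$. Let $j_i'\ge j_i$ be the first depth at which it is below $8$. The list $Z$ of all these depths has entropy $O(J\log K/K)$. We condition on $Z$ and reveal, in order,
\[ S_1,\ C_{j_1},\ C_{j_1'},\ S_1',\ \dots,\ S_\nu,\ C_{j_\nu},\ C_{j_\nu'},\ S_\nu',\ p,\ C. \]

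Each $S_i'$ costs $O(1)$ bits, because $p$ meets a known cell of $i$-width below $8$. By Gibbs' inequality, $S_i$ costs at most $\E\log(|S_{i-1}'|/|S_i|)$, and $p$ costs at most $\E\log|S_\nu'|$. By~\eqref{eq:saving}, these costs total at most $\log|B|-(K-O(1))\nu$.

We have $\Phi=H(C)+\alpha(H(p,C)-\log|B|)$. Thus, up to an error $O(\nu)$, the score is bounded by the following contributions of the depth intervals. We credit the saving $\alpha K$ to $[j_i,j_i']$.

Consider $[j_{i-1}',j_i]$, of length $l>0$. The cell at depth $j_i-b$ meets one of the hyperplanes $\zeta_i=\pm2^{K+1}$, and these are determined by $S_i$. So this interval contributes at most $\varphi l+\sigma(l)+O(1)$. The same bound holds for the final interval $[j_\nu',J]$, where $p$ is known.

Now consider $[j_i,j_i']$, of length $l$. It contributes at most
\[ G=(1+\alpha)H(C_{j_i'}\mid C_{j_i})-\alpha K\le2(d+1)l-\alpha K. \]
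For a second bound, let $l>0$. Let $z_m$ and $\mu_m$ be the vertices and barycentric coordinates of $C_{j_i}$, and regard $\lambda$ as a function on $\R^d$. The functions $f_m=\lambda(z_m)\mu_m/\lambda$ sum to $1$, and $\zeta_i=\sum_m\zeta_i(z_m)f_m$. Comparing widths, some $f_m$ varies by more than $2^{-K}/(d+1)$ on the cell at depth $j_i'-b$.

That cell therefore meets one of $O(2^K)$ fixed level sets of $f_m$. For each $m$ these are all vertical or form a chain, and naming one costs $K+O(1)$ bits. After conditioning on $m$, Lemma~\ref{lem:chain} gives $G\le(\varphi-c)l+O(1)$.

Use the first bound when $l\le\alpha K/(4d+4)$, and the second otherwise. In both cases $G\le\varphi l-c'K+O(1)$ for a constant $c'>0$. Adding all contributions yields
\[ \varphi J-o(J)\le\varphi J-c'K\,\E\nu+O(J\log K/K)+\E\sum\sigma(l). \]
The last sum has $O(J/K)$ terms, whose lengths total at most $J$. Since $\sigma(l)=o(l)$, it is at most $J$ times a quantity that tends to zero as $K\to\infty$.
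\end{proof}

\subsection{Differences are nearly constant}

\begin{lemma}\label{lem:rigid}
There is $B'\subseteq B$ with $\log(|B|/|B'|)=O(\beta J)$ and the following property. Let $g=p-q$ for distinct $p,q\in B'$. Let $\lambda$ be a main chart, let $x=x_v$ and $x'=x_{v'}$ be samples, and put $a=(g/\lambda)(x)$ and $a'=(g/\lambda)(x')$. If $|a'|\le4|a|$ and $|g/\lambda|\le J|a|$ on $D_v\cup D_{v'}$, then
\[ |a'-a|\le|a|/(4d). \]
\end{lemma}
\begin{proof}
\emph{Bad atoms.} Fix $\lambda$, $x=x_v$, $s$, and $w$. We measure values in units of $2^{-w}$, and put $T=2^{3K}$. An \emph{atom} is a nonempty intersection of a ball $Q\in\Q_w(\Sigma)$ with an interval $I\in\D^s_w$, for values at $x$.

For every sample $x_{v'}$, including $x$, choose an interval $W$ of some $\D^{s'}_{w-4K}$ that contains the $2T$-neighborhood of the atom's values at $x_{v'}$. This is possible by~\eqref{eq:parallel}. Let $Q_{v'}\supseteq Q$ be the ball of $\Q_w(D_{v'})$ containing $Q$. The atom is \emph{bad} if one of the following holds.
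\begin{enumerate}[(a)]
\item For some $v'$, with values at $x_{v'}$, the distributions of $\D^{s'}_{w+K'}$ on $Q\cap W$ and on $Q_{v'}\cap W$ differ by more than $\eta$ in total variation.
\item $Q$ has at least $2^{K^2}$ times as many values within distance $2^{4K+1}$ of $I$ as within distance $1$ of $I$.
\item $w$ is flat for the members of the atom.
\end{enumerate}

We bound the expected number of bad atoms containing $p$, over all $\lambda,v,s,w$. Type (a) contributes $O(\xi J/\eta^2)$, by Pinsker's inequality and Lemma~\ref{lem:samples}(ii). In case (b) there is an $s'$ for which the $\D^{s'}_w$-interval of $p$ has probability at most $2^{-K^2}$, given $Q$ and $\D^{s'}_{w-4K-3}$. So type (b) contributes at most
\[ K^{-2}\sum H(\D^{s'}_w\mid\D^{s'}_{w-4K-3})=O(J/K). \]
Type (c) is covered by Lemma~\ref{lem:flat}. By the order of our choices, the total is at most $\beta^2J$.

Let $\pi_w(p)$ be the fraction of $Q_v\cap I$ that lies in the same half of $I$ as $p$. On any atom, the mean of $-\log\pi_w$ is at most $1$ plus the relative entropy between the distributions of the halves on $Q\cap I$ and on $Q_v\cap I$. By the chain rule and Lemma~\ref{lem:samples}(ii),
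\begin{equation}\label{eq:bad}
\E\sum_{\text{bad}}-\log\pi_w\le\beta^2J+\sum I\big(\D^s_{w+1};\Q_w(\Sigma)\bigm|\D^s_w,\Q_w(D_v)\big)\le2\beta^2J.
\end{equation}

\emph{The subset.} For all $\lambda,v,s,w$, select each set $Q_v\cap I$ independently with probability $\beta$. In a selected set choose one half of $I$, with probability proportional to its number of members, and delete the members of the other half. In an unselected set delete the members of bad atoms.

For fixed $\lambda,v,s$, the sets containing $p$ are nested, so $\prod_w\pi_w\ge1/|B|$. Also $1-\beta(1-\pi)\ge\pi^{\beta}$. Thus $p$ survives with probability at least
\[ |B|^{-O(\beta)}\prod_{\text{bad}}\beta\pi_w. \]
By~\eqref{eq:bad} and Jensen's inequality, some outcome leaves a set $B'$ of size at least $2^{-O(\beta J)}|B|$.

\emph{Profiles.} Let $\psi$ be $1$ on $[-5,5]$, zero outside $[-6,6]$, and linear in between. The \emph{profile} of $p$ in a set $X\ni p$ at a sample $x'$ is $F(t)/F(0)$, where
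\[ F(t)=\sum_{h\in X}\psi\big(Y_{x'}(h)-Y_{x'}(p)-t\big). \]

Suppose that the atom of $p$ is not bad, and let $|t|\le T$. Since (b) fails, the profile of $p$ in $Q$ at $x$ is at most $2^{K^2}$. For the same reason, $F(0)\ge2^{-K^2}|Q\cap W|$ at each sample, with $X=Q$. By~\eqref{eq:parallel} and the failure of (a), this profile differs from the profile of $p$ in $Q_{v'}$ at $x_{v'}$ by
\[ O_K(\eta+2^{-K'})+o(1), \]
for every $v'$. We write $\approx$ for equality up to such an error.

\emph{The property.} Let $p,q$ be as in the statement. Choose $w$ so that $1/4\le|a|<1/2$ in units of $2^{-w}$. Choose $s$ so that the values of $p$ and $q$ at $x$ lie in different halves of one interval $I\in\D^s_w$; the five shifts allow this.

By hypothesis, $p$ and $q$ lie in a common ball $Q_v$ and in a common ball $Q_{v'}$. Both survived, so $Q_v\cap I$ was not selected and neither of their atoms is bad.

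Let $f$ be the profile of $p$ in its ball $Q$ at $x$. The profiles of $p$ in $Q_v$ and in $Q_{v'}$ are both $\approx f$. The profiles of $q$ in these two sets arise from them by shifting by $a$ and $a'$, respectively, and normalizing. They are also approximately equal to each other, and at most $2^{K^2}+1$. Evaluating at $-a$ and $-a'$ shows that $f(a),f(a')\ge2^{-K^2-2}$. Therefore
\[ f(t+\omega)\approx\vartheta f(t)\quad(|t|\le T-3),\qquad\text{where }\omega=a'-a,\quad\vartheta=f(a')/f(a). \]

Since $\eta$ and $K'$ are chosen after $K$, iteration gives $|f(j\omega)-\vartheta^j|\le1/10$ for $|j|\le T/4$. As $f\le2^{K^2}$, we obtain $\vartheta^{\pm T/4}\le2^{K^2+1}$. Consequently $1/3\le f(j\omega)\le3$ for $|j|\le2^{2K}$.

Suppose that $|\omega|>|a|/(4d)$. Then these points $j\omega$ have gaps at most $3$ and extend beyond $\pm2^{K+1}$. Consider the interval of $\D^s_{w-K}$ that contains the value of $p$. Each of its unit intervals contains at most $3F(0)$ members of $Q$. The whole interval contains at least $2^K/20$ disjoint supports of the corresponding translates of $\psi$, and hence at least $2^KF(0)/60$ members. So $w$ is flat for $p$, a contradiction.
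\end{proof}

\subsection{Proof of Theorem~\ref{thm:cover}}

We first define a path $u_1,\dots,u_{d+2}$ in the frame. Each main chart $\lambda$ gives projective coordinates in which all functions $p/\lambda$ are affine. Given $u_i$ and $\lambda$, choose $d$ vertex-disjoint simplices on the samples of the children of $u_i$. Choose them one after another, each of maximum volume in these coordinates among the remaining samples. They are nondegenerate by (F1). Every unused sample has barycentric coordinates in $[-1,1]$ with respect to each of them.

Over all main charts, at most $d^3$ children are used. There are at most $2d^3$ hyperplanes on which one of these barycentric coordinates is $\pm2$. By (F1) they meet the bases of at most $2d^3(d-1)$ children. Since there are $2d^4$ children, some unused child $u_{i+1}$ has all these coordinates in $[-2,2]$ throughout its base.

\begin{lemma}\label{lem:final}
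$B'$ is a chain over the base of $u_{d+2}$.
\end{lemma}
\begin{proof}
Let $g=p-q$ for distinct $p,q\in B'$. Call a sample $x_v$ \emph{regular} if $g$ has no zero on $\Sigma_v$. By (F1), at most $d-1$ children of a node have irregular samples.

For a regular sample we have $|g|=\sum_i|g(y_i)|\mu_i$ on $E_v$, where $y_i$ and $\mu_i$ are the vertices and charts of $E_v$. By (F3), the term that is largest at $x_v$ is at least half of every other term throughout $D_v$. By Lemma~\ref{lem:samples}(i), there is then a main chart $\lambda$ for which $g/\lambda$ varies by a bounded factor on $D_v$. Call one such $\lambda$ the \emph{type} of $x_v$. If two samples have type $\lambda$, then $|g/\lambda|$ differs between them by a factor at most $2$. This follows from Lemma~\ref{lem:rigid}, with $x$ the sample where it is larger.

For $i\le d+1$, let $X_i$ be the set of regular samples of the children of $u_i$ other than $u_{i+1}$. These sets are nonempty and there are only $d$ types. So for some $i\ge2$, every type $\lambda$ occurring in $X_i$ also occurs at a sample $x_\lambda\in X_1\cup\dots\cup X_{i-1}$. Put $a_\lambda=(g/\lambda)(x_\lambda)$.

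The samples $x_\lambda$ belong to leaves outside the subtree of $u_i$. By (F3), one of these types $\lambda$ satisfies
\[ |a_{\lambda'}|\lambda'\le2|a_\lambda|\lambda\quad\text{on }\Sigma_{u_i} \]
for all types $\lambda'$ occurring in $X_i$. For every $x_v\in X_i$ it follows that $|(g/\lambda)(x_v)|\le4|a_\lambda|$, and that $|g/\lambda|$ is at most a bounded multiple of $|a_\lambda|$ on $D_v$. Lemma~\ref{lem:rigid} gives
\[ |(g/\lambda)(x_v)-a_\lambda|\le|a_\lambda|/(4d)\qquad(x_v\in X_i). \]

One of the $d$ simplices chosen for $u_i$ and $\lambda$ has all its vertices in $X_i$. Hence $|g/\lambda-a_\lambda|\le|a_\lambda|/2$ on the base of $u_{i+1}$. So $g$ has no zero there, and none on the base of $u_{d+2}$.
\end{proof}

By (F4), there is a probe inside the cell of $u_{d+2}$ that uses only $B'$ and has score at least $(\varphi-O(\beta))J-o(J)$. By Lemmas~\ref{lem:final} and~\ref{lem:chain}, its score is at most $(\varphi-c)J+o(J)$. For small $\beta$ this is a contradiction. Therefore $\gamma<d-1+\delta$. Since $\delta$ was arbitrary, Theorem~\ref{thm:cover} holds in dimension $d$, and the induction is complete.\qed

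\section{Applications of the covering theorem}\label{sec:appl}

\subsection{$k$-sets and higher-order Voronoi diagrams}

\begin{theorem}\label{thm:ksets}
For fixed $d\ge2$ and $\varepsilon>0$, and all $k\ge1$, a set of $n$ points in general position in $\R^d$ has $O(n^{\lfloor d/2\rfloor}k^{\lceil d/2\rceil-1+\varepsilon})$ $k$-facets and $k$-sets.
\end{theorem}
\begin{proof}
By duality and reflection, it suffices to count the vertices of level $k$ in a simple upward arrangement. This also bounds the full-dimensional faces of level $k$, since each has a vertex of level between $k-d$ and $k$.

Apply Theorem~\ref{thm:cover} with $N=n$, $R=n+1$, and a cell $\Delta$ containing all vertices. Each face of level $k$ is then tiled, inside $\Delta$, by cells that no hyperplane meets. A vertex of level $k$ is an extreme point of the closure of the face just below it, so it is a vertex of one of the tiles. This gives the bound $O(n^{d-1+\varepsilon})$ for every level.

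The dependence on $k$ follows as in~\cite{AACS}. By the shallow cutting lemma~\cite{Mat}, the points of level at most $k$ in $\Delta$ are covered by $O((n/k)^{\lfloor d/2\rfloor})$ closed simplices whose interiors are met by $O(k)$ hyperplanes. A hyperplane that only touches a simplex contains one of its vertices, so there are $O(1)$ of these. By the bound just proved, each simplex contains $O(k^{d-1+\varepsilon})$ vertices of level $k$.
\end{proof}

Lifting to the paraboloid in $\R^{d+1}$ gives the following.

\begin{corollary}
The Euclidean order-$k$ Voronoi diagram of $n$ points in general position in $\R^d$ has complexity $O(n^{\lceil d/2\rceil}k^{\lfloor d/2\rfloor+\varepsilon})$.
\end{corollary}

\subsection{Colored $j$-facets and color Voronoi diagrams}

Following~\cite{BOP}, a \emph{colored $j$-facet} is an oriented hyperplane through $d$ of the points whose positive side contains exactly $j$ colors, none of them the color of a defining point. The \emph{minimal} order-$k$ color Voronoi diagram partitions space by the $k$ nearest colors, each color being represented by its nearest site. The \emph{maximal} diagram uses the $k$ farthest colors, each represented by its farthest site.

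\begin{corollary}\label{cor:color}
A set of $n$ colored points in general position in $\R^d$ has $O(n^{d-1+\varepsilon})$ colored $j$-facets for each $j$. Its minimal and maximal Euclidean order-$k$ color Voronoi diagrams have $O(n^{d+\varepsilon})$ vertices.
\end{corollary}
\begin{proof}
The second claim follows from the first by lifting. For the first, dualize and take the lower envelope of each color. Up to reflection, we must count the set $X$ of vertices of the arrangement of envelopes that have $j$ envelopes strictly below them~\cite{BOP}. The envelopes have at most $n$ facets in total, all convex.

We run the recursion from the proof of Lemma~\ref{lem:exposed}, assigning each vertex to a cell whose closure contains it. A facet is now \emph{active} if it meets the closure of the cell, and \emph{exceptional} if its relative boundary does. We apply Lemma~\ref{lem:cut} and Theorem~\ref{thm:cover} to the hyperplanes of active facets. Only $O(1)$ hyperplanes touch a cell without meeting it. So sizes decrease as before if we double the cutting parameters and stop at a large constant size. Each final cell receives $O(1)$ vertices.

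Within a cell, the upper sides of the non-exceptional active facets of one color are disjoint and lie above its envelope. If the color has an active facet but no exceptional one, they make up the whole part above the envelope. Hence the level with respect to the non-exceptional facets is constant on $X$, up to the number of exceptional facets. Inner children with few exceptional facets are therefore treated by Theorem~\ref{thm:cover} as before. We widen the range of levels by $d$, so that the closed cells cover $X$.

It remains to count heavy cells of size $N'=n/r^i$. Take a random sample of $s=O(ir^i)$ hyperplanes such that every face of its arrangement has diameter at most $N'$. The relative boundary of a facet is a convex surface in a $(d-1)$-flat. By the zone theorem for convex surfaces~\cite{APS}, it meets $O(s^{d-2}\log s)$ of these faces. Each face touches inner children of only one parent. So a facet is exceptional for $O(r^{i(d-2+\varepsilon/2)})$ inner children. We obtain the same recurrence as before, and thus $O(n^{d-1+\varepsilon})$ final cells.
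\end{proof}

\section{Concluding remarks}

The maximum number of halving hyperplanes of $n$ points in $\R^d$ is $n^{d-1+o(1)}$ for every fixed $d$. Our argument passes to extremal sequences and gives no explicit bound on the $o(1)$ term. How large can this term be?

Corollary~\ref{cor:color} has the right exponent as a function of $n$, but it does not improve for small $j$. Does the bound of Theorem~\ref{thm:ksets} hold for colored $k$-facets under every coloring?

\begin{thebibliography}{99}\small
\bibitem{AACS} P.~K. Agarwal, B. Aronov, T.~M. Chan, M. Sharir. On levels in arrangements of lines, segments, planes, and triangles. \emph{Discrete Comput. Geom.} 19, 1998.
\bibitem{ABFK} N. Alon, I. B\'ar\'any, Z. F\"uredi, D. Kleitman. Point selections and weak $\varepsilon$-nets for convex hulls. \emph{Combin. Probab. Comput.} 1, 1992.
\bibitem{APS} B. Aronov, M. Pellegrini, M. Sharir. On the zone of a surface in a hyperplane arrangement. \emph{Discrete Comput. Geom.} 9, 1993.
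\bibitem{BOP} S.~W. Bae, N. Oliver, E. Papadopoulou. Higher-order color Voronoi diagrams and the colorful Clarkson--Shor framework. SoCG 2025; arXiv:2504.06960.
\bibitem{BOP2} S.~W. Bae, N. Oliver, E. Papadopoulou. Abstract color Voronoi diagrams and circular sequences of color permutations. ESA 2026; arXiv:2607.05383.
\bibitem{Cha} B. Chazelle. Cutting hyperplanes for divide-and-conquer. \emph{Discrete Comput. Geom.} 9, 1993.
\bibitem{Cla} K.~L. Clarkson. A bound on local minima of arrangements that implies the upper bound theorem. \emph{Discrete Comput. Geom.} 10, 1993.
\bibitem{CS} K.~L. Clarkson, P.~W. Shor. Applications of random sampling in computational geometry, II. \emph{Discrete Comput. Geom.} 4, 1989.
\bibitem{Dey} T.~K. Dey. Improved bounds for planar $k$-sets and related problems. \emph{Discrete Comput. Geom.} 19, 1998.
\bibitem{ESS} H. Edelsbrunner, R. Seidel, M. Sharir. On the zone theorem for hyperplane arrangements. \emph{SIAM J. Comput.} 22, 1993.
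\bibitem{EK} M. Einsiedler, A. Katok. Invariant measures on $G/\Gamma$ for split simple Lie groups. \emph{Comm. Pure Appl. Math.} 56, 2003.
\bibitem{ELSS} P. Erd\H{o}s, L. Lov\'asz, A. Simmons, E.~G. Straus. Dissection graphs of planar point sets. In \emph{A Survey of Combinatorial Theory}, 1973.
\bibitem{Fur} H. Furstenberg. Ergodic fractal measures and dimension conservation. \emph{Ergodic Theory Dynam. Systems} 28, 2008.
\bibitem{GW} B. G\"artner, E. Welzl. A simple sampling lemma: analysis and applications in geometric optimization. \emph{Discrete Comput. Geom.} 25, 2001.
\bibitem{HPS} S. Har-Peled, M. Sharir. Relative $(p,\varepsilon)$-approximations in geometry. \emph{Discrete Comput. Geom.} 45, 2011.
\bibitem{Hoc} M. Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math.} 180, 2014.
\bibitem{HoS} M. Hochman, P. Shmerkin. Local entropy averages and projections of fractal measures. \emph{Ann. of Math.} 175, 2012.
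\bibitem{KT} N. Katoh, T. Tokuyama. $K$-levels of concave surfaces. \emph{Discrete Comput. Geom.} 27, 2002.
\bibitem{Lov} L. Lov\'asz. On the number of halving lines. \emph{Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.} 14, 1971.
\bibitem{Mat} J. Matou\v{s}ek. Reporting points in halfspaces. \emph{Comput. Geom.} 2, 1992.
\bibitem{MN} M. Mendel, A. Naor. Ramsey partitions and proximity data structures. \emph{J. Eur. Math. Soc.} 9, 2007.
\bibitem{OAI} OpenAI. A power saving for planar halving lines. Preprint, github.com/openai/math, 2026.
\bibitem{Orp} T. Orponen. On the projections of Ahlfors regular sets in the plane. Preprint, 2024.
\bibitem{Rub} N. Rubin. Improved bounds for point selections and halving hyperplanes in higher dimensions. arXiv:2403.00412, 2024.
\bibitem{Sha} M. Sharir. An improved bound for $k$-sets in four dimensions. \emph{Combin. Probab. Comput.} 20, 2011.
\bibitem{SST} M. Sharir, S. Smorodinsky, G. Tardos. An improved bound for $k$-sets in three dimensions. \emph{Discrete Comput. Geom.} 26, 2001.
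\bibitem{Toth} G. T\'oth. Point sets with many $k$-sets. \emph{Discrete Comput. Geom.} 26, 2001.
\bibitem{Wu} M. Wu. Projection theorems with countably many exceptions and applications to the exact overlaps conjecture. arXiv:2503.21923, 2025.
\end{thebibliography}

\end{document}
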